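\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\sc Remark}
\newtheorem{example}[theorem]{\sc Example}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\bP}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cU}{\mathcal U}
\newcommand{\fF}{\mathfrak F}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\DeclareMathOperator{\MS}{SS}
\DeclareMathOperator{\CC}{CC}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\Lim}{Lim}
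\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\rk}{rank}

\begin{document}

\title[Canyon sheaves and Lipschitz invariants]{Canyon sheaves, Lipschitz invariants and Whitney equisingularity of holomorphic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
To a holomorphic function germ in any number of variables we attach perverse sheaves on the tangent space, which replace the gradient canyons of the plane. Their lengths are bi-Lipschitz invariants, and one of them jumps in every family which violates the strict Thom condition along the parameter axis. This condition therefore holds as soon as the members of a family are bi-Lipschitz equivalent one by one, with no control on the homeomorphisms and no assumption on the singularities. For isolated singularities, such a family is Whitney equisingular. In at most four variables, we also show that the multi-scale distribution of the curvature of the Milnor fibre is a bi-Lipschitz invariant.
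\end{abstract}

\maketitle

\section{Introduction}

Henry and Parusi\'nski \cite{HP} discovered that the bi-Lipschitz classification of holomorphic function germs has moduli. P\u aunescu and Tib\u ar \cite{PT} then proved that, in two variables, bi-Lipschitz equivalence preserves the gradient canyons. These are the horns around the polar curves in which the curvature of the Milnor fibre concentrates \cite{GT}. More invariants have since been extracted from the canyons \cite{MPT1,MPT2,Ng}. All these constructions rest on Puiseux expansions and are confined to the plane.

In $n$ variables, the concentration of curvature is governed by Teissier's polar invariants \cite{Te2}. They are constant in Whitney equisingular families of isolated singularities, but may vary in topologically trivial ones \cite{BS1}. Does the Lipschitz type control them? It controls the multiplicity \cite{RT}, and also \L ojasiewicz exponents and log canonical thresholds \cite{BF}. Particular $\mu$-constant families which are not Whitney equisingular are known not to be Lipschitz trivial \cite{Ko,BFN}. The closest general result is that of Neumann and Pichon \cite{NP}: a family of normal surfaces with constant outer Lipschitz geometry is Zariski equisingular. In higher dimensions the difficulty is that a bi-Lipschitz map ignores hyperplane sections. For sets of higher codimension it may even change the multiplicity \cite{BFSV}.

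We answer the question for families, in all dimensions and for arbitrary singularities. We use the following weak form of bi-Lipschitz equivalence.

\begin{definition}\label{d:equiv}
Two holomorphic germs $f,g:(\C^n,0)\to(\C,0)$ are \emph{Lipschitz equivalent} if there is a bi-Lipschitz homeomorphism $\varphi:(\C^n,0)\to(\C^n,0)$ such that, near $0$:
\begin{enumerate}
\item[(a)] $c^{-1}|f|\le |g\circ\varphi|\le c|f|$ for some constant $c$;
\item[(b)] on $\{f\ne0\}$, the $\C^*$-valued map $g\circ\varphi$ is homotopic to $f$ or to $\bar f$.
\end{enumerate}
\end{definition}

This includes the right equivalence $f=g\circ\varphi$ of \cite{HP,PT}, as well as the bi-Lipschitz right-left and contact equivalences. Condition (b) is automatic if $f$ and $g$ are irreducible.

Let $F(z,t)=f_t(z)$ be holomorphic near the origin of $\C^n\times\C$, with $f_t(0)=0$. Our main result is Theorem \ref{t:main}:

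\smallskip
\emph{If $f_t$ is Lipschitz equivalent to $f_0$ for a sequence of values $t\neq 0$ tending to $0$, then near the origin}
\begin{equation}\label{W}\tag{W}
|\partial_tF|\le C\,|z|\,|\nabla_zF| .
\end{equation}
\emph{If moreover $f_0$ has an isolated singularity, then the family is Whitney equisingular, and the sequence $\mu^*(f_t)$ and the polar invariants of $f_t$ are constant.}
\smallskip

Inequality \eqref{W} is Teissier's condition (c), also called the strict Thom condition along the $t$-axis. No trivialisation of the family is assumed. The homeomorphisms for different $t$ are unrelated, and their Lipschitz constants may blow up as $t\to0$. The proof therefore has to produce invariants of a single germ which detect every failure of \eqref{W}.

These invariants come from the \emph{canyon sheaves} $Q_q(f)$, indexed by the rationals $q>0$. The perverse sheaf $Q_q(f)$ lives on the tangent space and records the vanishing cycles of $f$ in the zone $|f|\ll|z|^q$. Counting its simple constituents according to the dimension of their supports gives a vector $\ell_q(f)\in\Z^n$. We prove:

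\smallskip
\emph{The vectors $\ell_q(f)$ are Lipschitz invariants} (Theorem \ref{t:inv}).

\emph{If \eqref{W} fails, then there is $q$ such that $\ell_q(f_0)>\ell_q(f_t)$ in the lexicographic order, for all small $t\ne0$} (Theorem \ref{t:semi}).
\smallskip

The same construction computes the curvature of the Milnor fibre at each scale. This gives a statement about pairs of germs, Theorem \ref{t:four}: \emph{for $n\le4$, Lipschitz equivalent germs with isolated singularities have the same polar invariants, and their Milnor fibres have the same total curvature.} We do not know whether this holds for arbitrary pairs when $n\ge5$. Nor do we treat homeomorphisms which only match the zero sets.

\begin{example}
Let $n=2$, take generic coordinates, and let $q$ be at least the multiplicity of $f$. Then $Q_q(f)$ is supported on the multiple lines of the tangent cone. Its rank on such a line is the number of polar arcs tangent to it along which $f$ has order $>q$. Thus it counts the polars in the clusters of canyons of \cite{PT} lying beyond the level $q$.
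\end{example}

\begin{example}
Consider the Brian\c con--Speder family $f_t=z^5+tzy^6+y^7x+x^{15}$. Fix a generic $(x,y)$ of size $r$ and view $f_t$ as a function of $z$. Its four critical values have size $r^8$ if $t=0$, and $r^{15/2}$ if $t\neq0$. So the generic rank of $Q_{15/2}(f_t)$ on the plane $\{z=0\}$ is $4$ for $t=0$ and $0$ otherwise.
\end{example}

\section{Canyon sheaves}\label{s:sheaves}

\subsection{Recollections}
Sheaves have coefficients in $\F=\Z/2\Z$. The finiteness of the field is used only in Lemma \ref{l:lim}. For a constructible complex $K$, we write $\chi(K)$ for its stalkwise Euler characteristic, $\MS(K)$ for its microsupport and $\CC(K)$ for its characteristic cycle. We denote by $\psi_g$ the nearby cycle functor, by $\Psi_g=\psi_g[-1]$ its perverse version, and by $\Phi_g$ the perverse vanishing cycles. There is a triangle $K|_{g=0}[-1]\to\Psi_gK\to\Phi_gK$. We use the following facts, see \cite{KS,Sch}, and \cite{Gi,Sab} for (F3).

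\begin{enumerate}
\item[(F1)] $\Psi_g$ and $\Phi_g$ are exact functors on perverse sheaves. One has $\psi_gK\simeq(Rj_*j^*K)|_{g=0}$, where $j$ is the inclusion of $\{g\in\R_{>0}\}$. The stalks of iterated nearby cycles are the cohomology groups of the iterated Milnor fibres in small closed balls. Both functors commute with restriction to a submanifold transversal to a Whitney stratification adapted to $K$ and to $\{g=0\}$.
\item[(F2)] If $K$ is perverse, $\CC(K)$ is an effective conic Lagrangian cycle with support $\MS(K)$, compatible with non-characteristic restriction. If the graph of $dg$ meets $\MS(K)$ at an isolated point over $p$, then near $p$ the sheaf $\Phi_{g-g(p)}K$ is a vector space placed at $p$ in degree $0$, whose dimension is the intersection number.
\item[(F3)] If $K$ is perverse on the product of a manifold with a disc of coordinate $\rho$, then $\CC(\Psi_\rho K)$ is the limit, as $\rho\to0$, of the cycles $\CC(K|_{\rho}[-1])$.
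\end{enumerate}

\subsection{The definition}
Let $f\not\equiv0$ and let $q=a/b>0$ be rational. Set
\[
G(v,\rho):=\rho^{-a}f(\rho^bv),\qquad Y:=\{(v,w,\rho)\mid \rho\ne0,\ w=G(v,\rho)\}\subset\C^n\times\C\times\C .
\]
Thus we look at $f$ at distance $r=\rho^b$ from the origin, and measure its values in the unit $r^q$. The perverse sheaf $E_q(f):=\psi_\rho\F_Y[n]$ on $\C^n\times\C$ is a weighted form of Verdier's specialization \cite{Ve} of the graph of $f$.

\begin{definition}
The \emph{canyon sheaf of level $q$} is the perverse sheaf $Q_q(f):=\Phi_wE_q(f)$ on $\C^n$. The \emph{tube complex} and the \emph{Milnor complex} are
\[
T_q(f):=(\psi_\rho\F_Y)|_{w=0},\qquad M_q(f):=\psi_w\psi_\rho\F_Y .
\]
\end{definition}

In the Grothendieck group we have
\begin{equation}\label{eq:K0}
[Q_q]=(-1)^{n-1}\bigl([M_q]-[T_q]\bigr).
\end{equation}
The set $Y$ is stable under the action $(v,w,\rho)\mapsto(\lambda^bv,\lambda^aw,\lambda^{-1}\rho)$ of $\C^*$. Hence the microsupports of $Q_q$, $T_q$ and $M_q$ are stable under homotheties. By Chow's theorem these complexes are \emph{conic}, meaning constructible with respect to a finite stratification by algebraic cones.

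\subsection{The length vector}
Let $U:=\C^n\setminus\{0\}$. A conic perverse sheaf on $U$ has finite length. Its simple constituents are intersection complexes $\IC(Z,L)$, where $Z$ is an irreducible cone and $L$ is a simple local system on a Zariski open subset of $Z$. Let $\ell$ be the additive function on conic complexes on $U$, with values in $\Z e_n\oplus\dots\oplus\Z e_1$, such that
\[
\ell(\IC(Z,L))=\rk(L)\,e_{\dim Z}\qquad\text{for simple }L .
\]
We order these vectors lexicographically, starting from the coefficient of $e_n$. We set
\[
\ell_q(f):=\ell(Q_q(f)|_U).
\]

\begin{lemma}\label{l:top}
Let $h:U\to U$ be a homeomorphism. If $K$ and $h_*K$ are both conic, then $\ell(K)=\ell(h_*K)$.
\end{lemma}

\begin{proof}
We use induction on the dimension $k$ of the support $Z$ of $K$. Let $Z^\circ$ be the set of points near which $Z$ is a topological $2k$-manifold and all the cohomology sheaves of $K|_Z$ are locally constant. It is a union of Whitney strata, so $Z':=Z\setminus Z^\circ$ is a closed algebraic cone of dimension $<k$. The definition is topological, so $h(Z^\circ)$ and $h(Z')$ are the corresponding sets for $h_*K$.

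Removing a nowhere dense analytic subset from a connected component of $Z^\circ$ leaves it connected, and the inclusion is surjective on fundamental groups. Hence the closure $Z_i$ of a connected component $Z_i^\circ$ is irreducible, and a simple local system on $Z_i^\circ$ remains simple on Zariski open subsets. The same holds for $h(Z_i^\circ)$.

Filter the cohomology sheaves of $K|_{Z^\circ}$ by simple local systems. This writes $[K]$ as $[K|_{Z'}]$ plus a combination of classes of extensions by zero
\[
[j_!L[k]]=[\IC(Z_i,L)]-[\IC(Z_i,L)|_{Z'}].
\]
By the topological invariance of intersection complexes (\cite[\S4]{GM}, \cite[V.4]{Bo}), $\IC(Z_i,L)$ restricts to $L[k]$ on $Z_i^\circ$, which justifies this formula, and $h_*\IC(Z_i,L)\simeq\IC(h(Z_i),h_*L)$. These two simple sheaves have the same $\ell$. The induction hypothesis applies to the terms supported on $Z'$.
\end{proof}

\section{The correspondence of canyon sheaves}\label{s:inv}

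\begin{theorem}\label{t:inv}
Let $f$ and $g$ be Lipschitz equivalent. There is a bi-Lipschitz homeomorphism $h$ of $\C^n$, with $h(0)=0$, such that for every $q$
\[
h_*T_q(f)\simeq T_q(g),\qquad h_*M_q(f)\simeq M_q(g).
\]
In particular $\ell_q(f)=\ell_q(g)$.
\end{theorem}

As in Sampaio's theorem on tangent cones \cite{Sam}, $h$ is a limit of rescalings of $\varphi$. We first describe $T_q$ and $M_q$ using only a sequence of radii, and using $|f|$ only up to a bounded factor.

Let $p:X\to\C^n$ be a continuous map and $\fF$ a filter basis of open subsets of $X$. On $X^+:=X\sqcup\C^n$ take the topology generated by the open subsets of $X$ and the sets $(A\cap p^{-1}B)\sqcup B$, with $A\in\fF$ and $B\subset\C^n$ open. Let $j:X\to X^+$ be the inclusion, and put $\Lim(X,\fF):=(Rj_*\F_X)|_{\C^n}$. Its stalk cohomology at $v$ is
\[
\varinjlim_{B\ni v,\ A\in\fF}H^*(A\cap p^{-1}B;\F).
\]

For $r\in(0,1)$ write $G=r^{-q}f(rv)$. We consider two spaces, with $p$ the projection to $v$, and filter bases indexed by $N\ge1$:
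\begin{align*}
X_T&=\{(v,r)\}, & A_N&=\{r<1/N,\ |G|<1/N\},\\
X_M&=\{(v,r,u)\mid G=e^u\}, & A_N&=\{r<|G|^N,\ |G|<1/N\}.
\end{align*}
Fix a non-principal ultrafilter $\cU$ on the integers $k\ge2$. Let $X'_T$ and $X'_M$ be the subspaces where $r$ is of the form $1/k$. Give them the filter bases $\fF'$ formed by the sets $A_N\cap\{1/r\in I\}$, $I\in\cU$.

\begin{lemma}\label{l:lim}
$T_q(f)\simeq\Lim(X'_T,\fF')$ and $M_q(f)\simeq\Lim(X'_M,\fF')$.
\end{lemma}

\begin{proof}
The space $X_T^+$ is the union of the graph of $G$ and of $\C^n\times\{0\}\times\{0\}$ inside $\C^n\times\C\times[0,1)$. So $\Lim(X_T,\{A_N\})=T_q$ by (F1).

Next, $M_q$ is obtained by pulling back $\psi_\rho\F_Y$ along $w=e^u$, pushing it forward, and restricting to $w=0$. The set $A_N\subset X_M$ is the trace of a neighbourhood of $\{r=0,\ |e^u|<1/N\}$. Restriction therefore defines a morphism $\Lim(X_M,\{A_N\})\to M_q$.

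Let $B$ be a small ball centred at $v$. By Hardt's triviality theorem and the \L ojasiewicz inequality, for large $N$ the subanalytic map $(r,|G|)$ on $X_T\cap p^{-1}B$ is a trivial fibration over the cell $\{(r,\delta)\mid 0<r<\delta^N,\ 0<\delta<1/N\}$. Hence $A_N\cap p^{-1}B\subset X_M$ is homotopy equivalent to the infinite cyclic cover of any one fibre. For $r\ll\delta\ll\operatorname{radius}(B)$, this cover has the homotopy type of the iterated Milnor fibre which computes $(M_q)_v$. So our morphism is an isomorphism.

It remains to restrict to $r=1/k$. By the same triviality, for large $k$ the slice $\{r=1/k\}$ of $A_N\cap p^{-1}B\subset X_M$ has the same cohomology $H$ as the whole set. The group $H$ is finite, so the diagonal map $H\to\varinjlim_{I\in\cU}\prod_{k\in I}H$ is bijective. Thus the restriction $\Lim(X_M,\{A_N\})\to\Lim(X'_M,\fF')$ is an isomorphism. The argument for $X_T$ is the same, using that $\{|G|<1/N\}\cap p^{-1}B$ is trivial over an interval $0<r<r_0$.
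\end{proof}

\begin{proof}[Proof of Theorem \ref{t:inv}]
The maps $\varphi_k(v):=k\varphi(v/k)$ are uniformly bi-Lipschitz on balls which exhaust $\C^n$. By Arzel\`a--Ascoli, they converge locally uniformly along $\cU$ to a bi-Lipschitz homeomorphism $h$, and their inverses converge to $h^{-1}$.

The map $(v,1/k)\mapsto(\varphi_k(v),1/k)$ is a homeomorphism $X'_T(f)\to X'_T(g)$. By Definition \ref{d:equiv}(b) it lifts to a homeomorphism of the infinite cyclic covers $X'_M(f)\to X'_M(g)$. By Definition \ref{d:equiv}(a) it multiplies $|G|$ by a factor bounded above and below. So in both cases it preserves the filter generated by $\fF'$, and it extends by $h$ to a homeomorphism of the spaces $X^+$. Lemma \ref{l:lim} gives the two isomorphisms. The last assertion follows from \eqref{eq:K0} and Lemma \ref{l:top}.
\end{proof}

\section{Generic polars}\label{s:polars}

In this section $n\ge2$ and $f$ has an isolated singularity of multiplicity $m\ge2$. The section is not needed for the proof of \eqref{W}.

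\subsection{A dictionary}
Let $\Gamma_j$ be the branches of the polar curve of $f$ with respect to a generic linear form $l$. Let $m_j$ be the multiplicity of $\Gamma_j$, let $\varepsilon_j+m_j$ be its intersection number with $\{f=0\}$, and set $h_j:=(\varepsilon_j+m_j)/m_j\ge m$. By \cite{Te1,Te2} one has $\sum \varepsilon_j=\mu(f)$ and $\sum m_j=\mu^{(n-1)}(f)$. By \emph{polar invariants} we mean Teissier's Jacobian Newton polygon, or equivalently the step function
\[
\kappa_f(q):=\sum_{h_j\le q}(\varepsilon_j+m_j).
\]
The branch $\Gamma_j$ meets $\{f=\lambda\}$ in $\varepsilon_j+m_j$ points, at distance of order $|\lambda|^{1/h_j}$ from $0$. By Langevin's exchange formula \cite{La}, $\kappa_f(q)$ is therefore, up to a universal factor, the limit as $\lambda\to0$ of the total Gauss--Kronecker curvature of $\{f=\lambda\}$ in the ball of radius $|\lambda|^{1/q'}$, for $q'$ slightly larger than $q$.

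\begin{proposition}\label{p:curv}
For rational $q\ge m$ and generic $l$,
\[
\kappa_f(q)=(-1)^{n-1}\Bigl(\chi(M_q)(0)-\int_{\{l=1\}}\chi(M_q)\,d\chi\Bigr).
\]
\end{proposition}

\begin{proof}
The complex $M_q[n-1]=\Psi_wE_q$ is perverse and conic. The right hand side is the dimension of $\Phi_l(M_q[n-1])_0$. By (F2), it is the intersection number at $0$ of $\CC(M_q[n-1])$ with the graph of $dl$.

By (F3) applied twice, this cycle is the limit of the conormal spaces of the hypersurfaces $\{G(\cdot,\rho)=w\}$, where first $\rho\to0$ and then $w\to0$. Here we use that the hyperplanes $\{w=\mathrm{const}\neq0\}$ are non-characteristic for $E_q$, being transversal to the $\C^*$-orbits. So the intersection number counts the critical points of $l$ on these hypersurfaces which tend to $0$. Those coming from $\Gamma_j$ have $|v|$ of order $|w|^{1/h_j}|\rho|^{b(q/h_j-1)}$. They tend to $0$ if $h_j\le q$, and to infinity otherwise.
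\end{proof}

\subsection{Invariance of the curvature}

\begin{theorem}\label{t:four}
Let $n\le4$ and let $f,g$ be Lipschitz equivalent germs with isolated singularities. Then $\kappa_f=\kappa_g$. In particular $f$ and $g$ have the same $\mu^{(n-1)}$, and their Milnor fibres have the same limit total curvature.
\end{theorem}

\begin{proof}
By Definition \ref{d:equiv}(a), $f$ and $g$ have the same multiplicity $m$. For $q\ge m$, the complex $M_q(f)$ is supported on the tangent cone. Consider a component of this cone which has multiplicity $e$ in the initial form of $f$. A small transversal disc at a generic point meets $\{G=w\}$ in $e$ points, so $\chi(M_q)=e$ there, whatever $q$ is. Therefore
\[
\beta_f:=\chi(M_q(f))-\chi(M_m(f))
\]
is supported on a cone of dimension $\le n-2\le2$. By Theorem \ref{t:inv}, $\beta_f=\beta_g\circ h$.

On $U$ we can write uniquely $\beta_f=\sum a_i\mathbf 1_{Z_i}+\sum b_j\mathbf 1_{L_j}$, with irreducible two-dimensional cones $Z_i$ and lines $L_j$. As in the proof of Lemma \ref{l:top}, $h$ matches the two-dimensional components of the supports. So it carries this decomposition to that of $\beta_g$. Let $C_i=Z_i/\C^*$, a projective curve of degree $d_i$. Then
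\[
\int_{\{l=1\}}\beta_f\,d\chi=\sum a_i\bigl(2-b_1(C_i)-d_i\bigr)+\sum b_j .
\]
The Gysin sequence shows that $b_1(Z_i)=b_1(C_i)$ and that the torsion of $H^2(Z_i;\Z)$ has order $d_i$, an observation used in \cite{FFS}. So the integral is the same for $f$ and $g$. By Proposition \ref{p:curv}, $\kappa_f(q)-\kappa_f(m)=\kappa_g(q)-\kappa_g(m)$.

Thus $\kappa_f$ and $\kappa_g$ have the same jump $J(x)$ at every $x>m$. Finally, $\mu=\sum_{x\ge m}(1-1/x)J(x)$, and $\mu$ is an invariant of the embedded topological type \cite{Te1}. So the jumps at $m$ agree as well.
\end{proof}

\section{The degeneration of canyon sheaves}\label{s:deg}

Let $F(z,t)=f_t(z)$ be a holomorphic family over a small disc $D$. In $\C\{z,t\}$ let $\fm=(z_1,\dots,z_n)$, and let $J$ be the ideal generated by the components of $\nabla_zF$. Until \S\ref{ss:main} we assume $f_0\not\equiv0$ and $F\in\fm^2$. For $q>0$ consider the following weakening of \eqref{W}, required near the origin:
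\begin{equation}\label{Wq}\tag{W$_q$}
|\partial_tF|\le C\bigl(|z|\,|\nabla_zF|+|z|^q\bigr).
\end{equation}

\begin{lemma}\label{l:q0}
If \eqref{W} fails, there is a rational $q_0\ge2$ such that \eqref{Wq} holds exactly for $q\le q_0$.
\end{lemma}

\begin{proof}
Take a log resolution of $\fm$, $J$ and $(\partial_tF)$. Cover the fibre over the origin by finitely many charts centred on it. In each chart, $|z|$, $|z||\nabla_zF|$ and $|\partial_tF|$ are comparable to monomials $|y^\alpha|$, $|y^\beta|$ and $|y^\gamma|$, with $\alpha\ne0$. Then \eqref{Wq} says that, in each chart, $q\,\alpha\cdot x\le\gamma\cdot x$ on the rational cone $\{x\in\R_{\ge0}^{n+1}\mid\gamma\cdot x<\beta\cdot x\}$. As \eqref{W} fails, one of these cones has non-empty interior. So there is a largest such $q$, and it is rational. It is at least $2$ because $\partial_tF\in\fm^2$.
\end{proof}

We put $q_0=\infty$ if \eqref{W} holds.

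\begin{theorem}\label{t:semi}
For every rational $q\le q_0$ we have $\ell_q(f_0)\ge\ell_q(f_t)$ for all small $t\ne0$. If $q=q_0$, the inequality is strict.
\end{theorem}

This may be compared with the lexicographic semicontinuity of Massey's L\^e numbers \cite{Mas}. The proof occupies \S\S\ref{ss:limit}--\ref{ss:improve}, where we fix $q=a/b\le q_0$.

\subsection{The limit of the canyon sheaves}\label{ss:limit}
Let now $G(v,t,\rho):=\rho^{-a}F(\rho^bv,t)$, and let $\cY$ be its graph over $\{\rho\ne0\}$. We define perverse sheaves on $U\times\C\times D$, on $U\times D$ and on $U$, respectively:
\[
\cE:=\psi_\rho\F_\cY[n+1],\qquad \cQ:=\Phi_w\cE,\qquad P:=\Psi_t\cQ .
\]
Let $\Lambda:=\MS(\cE)$, and write its points as $(v,w,t;\xi,\eta,\tau)$. By (F2) and (F3), $\Lambda$ is the set of limits, as $\rho\to0$, of the multiples of the covectors $(\nabla_vG,-1,\partial_tG)$ at points of $\cY$.

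\begin{lemma}\label{l:nonchar}
On $\Lambda$ we have $v\cdot\xi+qw\eta=0$ and, locally uniformly in $v$,
\begin{equation}\label{eq:nonchar}
|\tau|\le C(|\xi|+|\eta|).
\end{equation}
Moreover $\cE|_t[-1]\simeq E_q(f_t)|_{U\times\C}$ for every $t\in D$, including $t=0$.
\end{lemma}

\begin{proof}
The conic Lagrangian $\Lambda$ is stable under the action induced by $(v,w)\mapsto(\lambda^bv,\lambda^aw)$. The first relation says that the Liouville form vanishes on the orbits. Condition \eqref{Wq} reads
\begin{equation}\label{eq:Gt}
|\partial_tG|\le C(|v||\nabla_vG|+|v|^q),
\end{equation}
which gives \eqref{eq:nonchar}.

Take $\rho$ real and let $j$ be the inclusion of $\{\rho>0\}$. By \cite[Theorem 6.3.1]{KS}, the bound \eqref{eq:nonchar} also holds on $\MS(Rj_*\F_{\cY\cap\{\rho>0\}})$. So the inclusion $i$ of a fibre $\{t=\mathrm{const}\}$ is non-characteristic for this complex, and $i^*\simeq i^![2]$ on it. Since $i^!$ commutes with $Rj_*$, so does $i^*$. We conclude by (F1).
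\end{proof}

\begin{lemma}\label{l:length}
$\ell(P)\ge\ell_q(f_t)$ for all small $t\ne0$.
\end{lemma}

\begin{proof}
The sheaf $\cQ$ is constructible for a Whitney stratification pulled back from $\bP^{n-1}\times D$. By compactness and homogeneity, we may shrink $D$ so that this stratification is locally trivial over $D\setminus\{0\}$, and so that $\cQ|_t[-1]\simeq Q_q(f_t)|_U$ for $t\neq0$, by (F1). A base change $t\mapsto t^N$ does not affect $P$. So we may assume that the strata over $D\setminus\{0\}$ have connected fibres.

Both sides of the inequality are additive in $\cQ|_{t\ne0}$. We may therefore replace $\cQ$ by a simple sheaf $\IC(\overline S,L)$, where $S$ is a stratum over $D\setminus\{0\}$, of dimension $k+1$. Since $\pi_1(S_t)$ is normal in $\pi_1(S)$, the local system $L|_{S_t}$ is semisimple by Clifford's theorem. So the fibre at $t$ has length vector $\rk(L)e_k$.

The nearby cycles are perverse and supported on $\overline S\cap\{t=0\}$, which is a non-empty cone of pure dimension $k$. Near a generic point of this cone, $S_t$ is a non-empty disjoint union of balls. So the nearby cycles have rank at least $\rk(L)$ there, and their length vector is at least $\rk(L)e_k$.
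\end{proof}

\subsection{The excess cone}\label{ss:excess}
Let $\cW\subset U\times\C\times D\times\bP^n$ be the closure of the set of points $(v,w,t,[\xi:w\eta])$, where $(v,w,t;\xi,\eta,\tau)\in\Lambda$ and $(\xi,w\eta)\ne0$. It is an analytic set. Let $H_\infty\subset\bP^n$ be the hyperplane where the last coordinate vanishes, and let $\cW_0:=\cW\cap\{w=t=0\}$. We denote:
\begin{itemize}
\item by $\mathcal C\subset T^*U$ the cone over $\cW_0\cap H_\infty$;
\item by $W_0$ the closure of $\cW_0\setminus H_\infty$;
\item by $Z\subset U$ the projection of $W_0$.
\end{itemize}
We call the closed algebraic cone $Z$ the \emph{excess cone}. Its emptiness is a form of the condition ``without slope'', under which iterated nearby cycles are known to commute \cite{Mai}. We need to measure the failure of this commutation.

\begin{lemma}\label{l:iso}
{\rm(a)} The cone $\mathcal C$ is isotropic. In particular $\dim\mathcal C\le n$.

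{\rm(b)} The set $\cW\setminus H_\infty$ has pure dimension $n+1$. Its intersection with $\{w=0\}$ has pure dimension $n$, and $t$ is locally constant on this intersection. In particular $W_0$ is empty or of pure dimension $n$.
\end{lemma}

\begin{proof}
On $\Lambda$ the Liouville form vanishes:
\begin{equation}\label{eq:liou}
\xi\cdot dv+\eta\,dw+\tau\,dt=0 .
\end{equation}
By \eqref{eq:nonchar}, $t$ is not constant on any component of $\Lambda$. Every irreducible nowhere dense analytic subset $N\subset\cW$ is dominated by a prime divisor in a smooth modification of a component of $\bP(\Lambda)$, on which the map to $\cW$ is holomorphic. We work at a generic point of such a divisor, with local equation $\sigma=0$.

(a) Let $N$ be a component of $\cW_0\cap H_\infty$. Choose coordinates $(\sigma,x)$ in which $t$ is a power of $\sigma$. Either $w\equiv0$, or $w=\sigma^eu$ with $u$ a unit. Normalise the covector so that $\xi$ is holomorphic and non-zero. Then $w\eta$ vanishes on the divisor. Evaluating \eqref{eq:liou} on $\partial_{x_i}$ gives
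\[
\xi\cdot\partial_{x_i}v+w\eta\,\partial_{x_i}u/u=0,
\]
without the second term if $w\equiv0$. So $\xi\cdot dv$ vanishes on the divisor, hence on $N$.

(b) The set $\cW\setminus H_\infty$ comes from the components of $\bP(\Lambda)$ on which $w\eta\not\equiv0$. They have dimension $n+1$, and forgetting $\tau$ is a finite map by \eqref{eq:nonchar}. This gives the dimensions. Suppose that $t$ is not constant on a component $N$ of $(\cW\setminus H_\infty)\cap\{w=0\}$. Choose coordinates $(\sigma,t,x)$ and normalise by $w\eta=1$, so that $\xi$ is holomorphic. Then \eqref{eq:liou} gives $\xi\cdot\partial_\sigma v+\partial_\sigma w/w=0$. This is impossible, since only the second term has a pole along the divisor.
\end{proof}

\begin{proposition}\label{p:excess}
We have $\ell_q(f_0)\ge\ell(P)$, with equality only if $Z=\emptyset$.
\end{proposition}

\begin{proof}
We prove the following two statements.
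\begin{enumerate}
\item[(A)] $Q_q(f_0)\simeq P$ on $U\setminus Z$.
\item[(B)] If $Z\ne\emptyset$ and $k=\dim Z$, then $(-1)^k\bigl(\chi(Q_q(f_0))-\chi(P)\bigr)>0$ at the generic points of each $k$-dimensional component of $Z$.
\end{enumerate}
By (A), the class $[Q_q(f_0)|_U]-[P]$ is a combination of simple sheaves supported in $Z$. So its length vector has no component along $e_j$ for $j>k$. Its component along $e_k$ is the sum of the numbers in (B). The proposition follows.

\smallskip\noindent
\textbf{Step 1.} \emph{A good ball.}
Choose a Whitney stratification of $U$, compatible with $Z$, whose conormal spaces contain $\mathcal C$. This is possible by Lemma \ref{l:iso}(a). For (A), let $v_0\notin Z$ and $S=\C^n$. For (B), let $v_0$ be a generic point of a $k$-dimensional component of $Z$, and let $S$ be an affine subspace of codimension $k$ transversal to $Z$ at $v_0$. Let $B$ be a small closed ball in $S$ centred at $v_0$. Then $B\cap Z\subset\{v_0\}$, and both $B$ and $\partial B$ are transversal to all strata.

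There is $\delta>0$ such that every point of $\Lambda$ with $v\in B$ and $|w|,|t|\le\delta$ satisfies:
\begin{enumerate}
\item[(i)] if $v\in\partial B$ and $\operatorname{Re}\xi$ vanishes on $T_v\partial B$, then $\xi=0$ and $w\eta=0$;
\item[(ii)] if $\xi|_S=0$ and $w\eta=0$, then $\xi=0$;
\item[(iii)] in case (A), if $\xi=0$, then $w\eta=0$.
\end{enumerate}
Indeed, counterexamples with $(w,t)\to0$ would give a limit of $(v,[\xi:w\eta])$ in $\cW_0$. In (i) this limit is in $H_\infty$ because $\partial B\cap Z=\emptyset$, and in (ii) it is in $H_\infty$ trivially. Both contradict transversality. In (iii) it would be a point of $W_0$ over $B$.

Let $R$ be the direct image of $\cE|_{B\times\C\times D}$ under the projection to the $(w,t)$-plane. Let $\Sigma$ be the set of $(v,w,t)$, with $v\in B$, $0<|w|\le\delta$ and $|t|\le\delta$, over which $\Lambda$ contains a covector with $\xi|_S=0$ and $\eta\ne0$. By (i), (ii) and \eqref{eq:nonchar}, the submanifolds $S\times\C\times\{t\}$ and $\partial B\times\C\times\{t\}$ are non-characteristic for $\cE$ in our range. By \cite[\S5.4]{KS}, each covector $(\eta,\tau)\in\MS(R)$ then lifts to a point of $\Lambda$ which either satisfies the hypothesis of (i) or has $\xi|_S=0$. Consequently:
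\begin{enumerate}
\item[($\alpha$)] $\MS(R)$ contains no covector $(0,\tau)$ with $\tau\ne0$;
\item[($\beta$)] on $\{w\ne0\}$, the complex $R$ is locally constant outside the image of $\Sigma$.
\end{enumerate}

By (ii) and \eqref{eq:nonchar}, $\Sigma$ is the part with $w\ne0$ of the projection of $\bP(\Lambda)\cap\{v\in S,\ \xi|_S=0\}$, which is analytic. By (i) it avoids $\partial B$. By \eqref{eq:liou}, $w$ is locally constant on each fibre $\Sigma_t$. So the components of $\Sigma_t$ are compact analytic subsets of an open ball, and $\Sigma_t$ is finite. We shrink $\delta$ so that $\Sigma_0=\emptyset$, and from now on take $|t|\ll\delta$. Then $R$ is locally constant near $\{|w|=\delta\}$. By ($\alpha$), its cohomology on the disc $\{|w|\le\delta\}\times\{t\}$ does not depend on $t$. Computing it at $t=0$ gives
\begin{equation}\label{eq:disc}
R\Gamma(\{|w|\le\delta\}\times\{t\},R)\simeq R_{(0,0)} .
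\end{equation}

\smallskip\noindent
\textbf{Step 2.} \emph{Proof of {\rm(A)}.}
By Lemma \ref{l:nonchar}, there are natural morphisms
\[
Q_q(f_0)=\Phi_w(\cE|_{t=0}[-1])\longleftarrow\cQ|_{t=0}[-1]\longrightarrow\Psi_t\cQ=P .
\]
Here $\Sigma=\emptyset$ by (iii), so $R$ is locally constant on $\{w\ne0\}$. It follows that both morphisms
\[
\psi_w(\cE|_{t=0})\longleftarrow(\psi_w\cE)|_{t=0}\longrightarrow\psi_t\psi_w\cE
\]
are isomorphisms at $v_0$. Indeed, on stalks they restrict the cohomology of $R$ from a contractible set $\{0<w<\delta,\ |t|<\delta'\}$ to one of its points. Also, the left side of \eqref{eq:disc} is now $R_{(0,t)}$. So $\cE|_{w=t=0}\to\psi_t(\cE|_{w=0})$ is an isomorphism at $v_0$. The triangle which defines $\Phi_w$ gives (A).

\smallskip\noindent
\textbf{Step 3.} \emph{The count in case {\rm(B)}.}
As $v_0$ is generic in $Z$, the submanifold $S\times\C\times D$ is transversal near $(v_0,0,0)$ to an adapted Whitney stratification. By (F1) we may compute all stalks at $v_0$ inside $S$. Fix a small $t\ne0$. Let $\chi_g$ be the generic value of $\chi(R)(\cdot,t)$, which is also $\chi(R)(\delta,0)$. Then
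\[
\chi(Q_q(f_0))(v_0)=\chi_g-\chi(R)(0,0),\qquad \chi(P)(v_0)=\chi_g-\chi(R)(0,t).
\]
Taking Euler characteristics in \eqref{eq:disc}, we obtain
\[
\chi(Q_q(f_0))(v_0)-\chi(P)(v_0)=\sum_{0<|c|<\delta}\bigl(\chi_g-\chi(R)(c,t)\bigr)=(-1)^k\sum_{p\in\Sigma_t}\mu_p .
\]
Here $\mu_p$ is the dimension of the vanishing cycles of $w$ at $p$ for the perverse sheaf $\cE|_{S\times\C\times\{t\}}[-k-1]$. The second equality is proper base change, with no contribution from $\partial B$ by (i). By (F2), each $\mu_p$ is positive. It remains to show that $\Sigma_t\ne\emptyset$.

\smallskip\noindent
\textbf{Step 4.} \emph{Existence of critical points.}
By Lemma \ref{l:iso}(b), the fibre of $W_0$ over $v_0$ is a subvariety of $\bP^n$ of dimension at least $n-k$. So it meets the $k$-dimensional linear subspace $\{\xi|_S=0\}$. The intersection avoids $H_\infty$, because $S$ is transversal to the strata. It is therefore finite. Let $x$ be one of its points.

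The conditions $v\in S$ and $\xi|_S=0$ are $n$ equations on the $(n+1)$-dimensional set $\cW\setminus H_\infty$. So their solution set has positive dimension at $x$. By Lemma \ref{l:iso}(b), and since $B\cap Z=\{v_0\}$, the point $x$ is isolated among the solutions with $w=0$. Hence there is a curve of solutions through $x$ on which $w\not\equiv0$. By \eqref{eq:nonchar}, its points with $w\ne0$ lift to $\Lambda$, so they project to $\Sigma$. As $\Sigma_0=\emptyset$, the function $t$ is not constant on this curve. Thus $\Sigma_t\neq\emptyset$ for all small $t\ne0$.
\end{proof}

\subsection{Improving the exponent}\label{ss:improve}
The next argument follows the pattern of Teissier's specialization of integral dependence \cite{Te1}: an inequality which holds for generic $t$ can only fail along a vertical exceptional divisor.

\begin{proposition}\label{p:improve}
If $q\ge2$ and $Z=\emptyset$, then $({\rm W}_{q'})$ holds for some $q'>q$.
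\end{proposition}

\begin{proof}
For rational $s>0$, let $X_s\subset\C^n\times\C^n\times D$ be the set of limits of
\[
\bigl(z/r,\ \nabla_zF(z,t)/r^s,\ t\bigr),\qquad r\to0 .
\]
It is the weighted normal cone of the graph of $\nabla_zF$ along the $t$-axis. Near $\{t=0\}$ it is the zero set of the initial ideal $\ini_s\fp\subset\C\{t\}[z,\xi]$ of $\fp=(\xi-\nabla_zF)$, where $z,\xi,t$ have weights $1,s,0$. From now on $s:=q-1$, and $s'=q'-1$ is a rational number slightly larger than $s$.

\smallskip\noindent
\textbf{Step 1.} \emph{We have $\dim\bigl(X_{s'}\cap\{t=0,\ v\ne0\}\bigr)\le n$.}

Let $\ini_\xi$ denote the part of lowest degree in $\xi$. Choose finitely many $g_i\in\fp$ such that the $\ini_\xi\ini_sg_i$ generate $\ini_\xi\ini_s\fp$. For $s'$ close to $s$ we have $\ini_{s'}g_i=\ini_\xi\ini_sg_i$. So, over $t=0$, the set $X_{s'}$ is contained in the normal cone of $X_s$ along $\{\xi=0\}$. Therefore, if $(v,\xi',0)\in X_{s'}$ with $v\ne0$ and $\xi'\ne0$, there are points $(v_i,\xi_i,t_i)\in X_s$ tending to $(v,0,0)$ with $[\xi_i]\to[\xi']$.

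Each $(v_i,\xi_i,t_i)$ is a limit of points $(v,\nabla_vG,t)$ as $\rho\to0$. Along such a sequence, $\partial_tG$ is bounded by \eqref{eq:Gt}. So is $G$, by \eqref{Wq} and the inequality $|F|\le C(|z||\nabla_zF|+|t||\partial_tF|)$, which one checks on arcs by the chain rule. Hence there are covectors $(v_i,w_i,t_i;\xi_i,-1,\tau_i)\in\Lambda$. By Lemma \ref{l:nonchar}, $w_i=v_i\cdot\xi_i/q\to0$. Any limit of $(v_i,[\xi_i:-w_i])$ thus lies in $\cW_0$, and in $H_\infty$ since $Z=\emptyset$. So $(v,\xi')\in\mathcal C$, and Lemma \ref{l:iso}(a) gives the bound.

\smallskip\noindent
\textbf{Step 2.} \emph{The valuative test.}

Write $s'=a'/b'$ and $I=J^{b'}+\fm^{a'}$. The zero set of $I$ is the $t$-axis. Consider the normalised blow-up of $\fm I$. It maps finitely to $(\C^{n+1},0)\times\bP^{n-1}\times\bP^N$, by means of generators of $\fm$ and of $I$. Let $\Delta$ be a component of the exceptional divisor which meets the fibre over the origin. Let $\nu$ be its valuation, and put $\alpha=\nu(\fm)>0$ and $\beta=\nu(J)$. By the valuative criterion for integral dependence \cite{LT}, it suffices to show that, for every $\Delta$,
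\begin{equation}\label{eq:val}
\nu(\partial_tF)\ge\alpha+\min(\beta,s'\alpha).
\end{equation}

Suppose that $\Delta$ dominates the $t$-axis. At a generic point take coordinates $(\sigma,t,x)$ with $\Delta=\{\sigma=0\}$, and let $\tilde F$ be the pull-back of $F$. It vanishes on $\Delta$, and $\partial_\sigma\tilde F=\nabla_zF\cdot\partial_\sigma z$. So $\nu(F)\ge\alpha+\beta$. Then $\partial_tF=\partial_t\tilde F-\nabla_zF\cdot\partial_tz$ has order at least $\alpha+\beta$, and \eqref{eq:val} holds.

Otherwise $\Delta$ lies over the origin, so its image in $\bP^{n-1}\times\bP^N$ has dimension $n$. There are three cases.

If $\beta>s'\alpha$, the map $\Delta\to\bP^N$ factors through $[z]\in\bP^{n-1}$. This is impossible for dimension reasons.

If $\beta=s'\alpha$, write $z=\sigma^\alpha z_1$ and $\nabla_zF=\sigma^\beta\xi_1$ at a generic point of $\Delta$. The map $\Delta\to\bP^{n-1}\times\bP^N$ factors through the class of $(z_1,\xi_1)$ modulo the $\C^*$-action of weights $(\alpha,\beta)$. So the points $(\lambda^\alpha z_1(x),\lambda^\beta\xi_1(x),0)$, with $x\in\Delta$ and $\lambda\in\C^*$, form a set of dimension $n+1$. They lie in $X_{s'}\cap\{t=0,\ v\ne0\}$, which contradicts Step 1.

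If $\beta<s'\alpha$, the map $\Delta\to\bP^N$ factors through $[\nabla_zF]$. So the centre of $\nu$ on the blow-up of $\fm J$ is an exceptional divisor. There are only finitely many such valuations, and they do not depend on $s'$. If $s'$ is close enough to $s$, none of them has $s<\beta/\alpha<s'$. Then $\beta\le s\alpha$, and \eqref{Wq} gives $\nu(\partial_tF)\ge\alpha+\beta$, which is \eqref{eq:val}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:semi}]
Proposition \ref{p:excess} and Lemma \ref{l:length} give $\ell_q(f_0)\ge\ell(P)\ge\ell_q(f_t)$. If $q=q_0$, then $Z\ne\emptyset$ by Proposition \ref{p:improve} and the maximality of $q_0$. So the first inequality is strict.
\end{proof}

\subsection{Families of constant Lipschitz type}\label{ss:main}

\begin{theorem}\label{t:main}
Let $F(z,t)=f_t(z)$ be holomorphic near the origin of $\C^n\times\C$, with $f_t(0)=0$. Suppose that $f_{t_k}$ is Lipschitz equivalent to $f_0$ for a sequence $t_k\to0$, $t_k\ne0$. Then:
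\begin{enumerate}
\item[(a)] $|\partial_tF|\le C|z||\nabla_zF|$ near the origin.
\item[(b)] If $F$ is reduced, the smooth part of $\{F=0\}$ satisfies the Whitney conditions along the $t$-axis.
\item[(c)] If $f_0$ has an isolated singularity, the family is Whitney equisingular. The sequence $\mu^*(f_t)$ and the distribution $\kappa_{f_t}$ of the curvature of the Milnor fibre do not depend on $t$, for small $t$.
\end{enumerate}
\end{theorem}

\begin{proof}
(a) If $f_0\equiv0$, then $F\equiv0$. If $f_0$ is non-singular, then $|\nabla_zF|$ is bounded below and $\partial_tF\in\fm$. In both cases (a) is clear. Otherwise all the $f_{t_k}$ are singular at $0$, by Definition \ref{d:equiv}(a), so $F\in\fm^2$. If \eqref{W} failed, Theorem \ref{t:semi} would give $\ell_{q_0}(f_0)>\ell_{q_0}(f_{t_k})$ for large $k$. This contradicts Theorem \ref{t:inv}.

(b) At a smooth point of $\{F=0\}$, the distance from the vector $\partial_t$ to the tangent hyperplane is $|\partial_tF|/|dF|\le C|z|$. This is Verdier's condition (w), which implies the Whitney conditions.

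(c) For families of isolated singularities, condition \eqref{W}, Whitney equisingularity and the constancy of $\mu^*$ are equivalent \cite{Te1,BS2}. They imply the constancy of the Jacobian Newton polygon \cite[Th\'eor\`eme 6]{Te2}.
\end{proof}

\begin{remark}
If $f_0$ has an isolated singularity, Theorem \ref{t:main} remains true when $\varphi$ in Definition \ref{d:equiv} is only quasiconformal. Indeed, the family is then $\mu$-constant, hence equimultiple by the theorem of Fern\'andez de Bobadilla and Pe\l ka \cite{FP}. A quasiconformal map sends small balls centred at $0$ to sets squeezed between two such balls of comparable radii. Comparing the maxima of $|f_0|$ and $|f_t|$ on them shows that $|\varphi(z)|$ is comparable to $|z|$. So the rescalings $\varphi_k$ and their inverses form normal families whose limits are homeomorphisms. This is all that the proof of $\ell_q(f_0)=\ell_q(f_t)$ in \S\ref{s:inv} uses.
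\end{remark}

\begin{thebibliography}{BFSV}

\bibitem[BFN]{BFN} L. Birbrair, A. Fernandes, W. Neumann, \emph{$\mu$-constancy does not imply constant bi-Lipschitz type}, arXiv:0809.0845.

\bibitem[BFSV]{BFSV} L. Birbrair, A. Fernandes, J. E. Sampaio, M. Verbitsky, \emph{Multiplicity of singularities is not a bi-Lipschitz invariant}, Math. Ann. 377 (2020).

\bibitem[BF]{BF} C. Bivi\`a-Ausina, T. Fukui, \emph{Mixed \L ojasiewicz exponents, log canonical thresholds of ideals and bi-Lipschitz equivalence}, arXiv:1405.2110.

\bibitem[Bo]{Bo} A. Borel et al., \emph{Intersection cohomology}, Progress in Math. 50, Birkh\"auser, 1984.

\bibitem[BS1]{BS1} J. Brian\c con, J.-P. Speder, \emph{La trivialit\'e topologique n'implique pas les conditions de Whitney}, C. R. Acad. Sci. Paris 280 (1975).

\bibitem[BS2]{BS2} J. Brian\c con, J.-P. Speder, \emph{Les conditions de Whitney impliquent $\mu^*$ constant}, Ann. Inst. Fourier 26 (1976).

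\bibitem[FFS]{FFS} J. Fern\'andez de Bobadilla, A. Fernandes, J. E. Sampaio, \emph{Multiplicity and degree as bi-Lipschitz invariants for complex sets}, J. Topol. 11 (2018).

\bibitem[FP]{FP} J. Fern\'andez de Bobadilla, T. Pe\l ka, \emph{Symplectic monodromy at radius zero and equimultiplicity of $\mu$-constant families}, Ann. of Math. 200 (2024).

\bibitem[GT]{GT} E. Garc\'ia Barroso, B. Teissier, \emph{Concentration multi-\'echelles de courbure dans des fibres de Milnor}, Comment. Math. Helv. 74 (1999).

\bibitem[Gi]{Gi} V. Ginsburg, \emph{Characteristic varieties and vanishing cycles}, Invent. Math. 84 (1986).

\bibitem[GM]{GM} M. Goresky, R. MacPherson, \emph{Intersection homology II}, Invent. Math. 72 (1983).

\bibitem[HP]{HP} J.-P. Henry, A. Parusi\'nski, \emph{Existence of moduli for bi-Lipschitz equivalence of analytic functions}, Compositio Math. 136 (2003).

\bibitem[KS]{KS} M. Kashiwara, P. Schapira, \emph{Sheaves on manifolds}, Springer, 1990.

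\bibitem[Ko]{Ko} S. Koike, \emph{The Brian\c con--Speder and Oka families are not biLipschitz trivial}, RIMS K\^oky\^uroku, Kyoto University.

\bibitem[La]{La} R. Langevin, \emph{Courbure et singularit\'es complexes}, Comment. Math. Helv. 54 (1979).

\bibitem[LT]{LT} M. Lejeune-Jalabert, B. Teissier, \emph{Cl\^oture int\'egrale des id\'eaux et \'equisingularit\'e}, Ann. Fac. Sci. Toulouse 17 (2008).

\bibitem[Mai]{Mai} Ph. Maisonobe, \emph{Cycles \'evanescents alg\'ebriques et topologiques par un morphisme sans pente}, J. Singul. 7 (2013).

\bibitem[Mas]{Mas} D. Massey, \emph{L\^e cycles and hypersurface singularities}, Lecture Notes in Math. 1615, Springer, 1995.

\bibitem[MPT1]{MPT1} P. Migus, L. P\u aunescu, M. Tib\u ar, \emph{On higher Lipschitz invariants}, arXiv:2504.13671.

\bibitem[MPT2]{MPT2} P. Migus, L. P\u aunescu, M. Tib\u ar, \emph{Bi-Lipschitz invariance of Newton polygons along gradient canyons}, arXiv:2601.12897.

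\bibitem[NP]{NP} W. Neumann, A. Pichon, \emph{Lipschitz geometry of complex surfaces: analytic invariants and equisingularity}, arXiv:1211.4897.

\bibitem[Ng]{Ng} N. Nguyen, \emph{A bi-Lipschitz invariant for analytic function germs}, arXiv:2504.17250.

\bibitem[PT]{PT} L. P\u aunescu, M. Tib\u ar, \emph{Concentration of curvature and Lipschitz invariants of holomorphic functions of two variables}, arXiv:1711.04643.

\bibitem[RT]{RT} J.-J. Risler, D. Trotman, \emph{Bi-Lipschitz invariance of the multiplicity}, Bull. London Math. Soc. 29 (1997).

\bibitem[Sab]{Sab} C. Sabbah, \emph{Quelques remarques sur la g\'eom\'etrie des espaces conormaux}, Ast\'erisque 130 (1985).

\bibitem[Sam]{Sam} J. E. Sampaio, \emph{Bi-Lipschitz homeomorphic subanalytic sets have bi-Lipschitz homeomorphic tangent cones}, Selecta Math. 22 (2016).

\bibitem[Sch]{Sch} J. Sch\"urmann, \emph{Topology of singular spaces and constructible sheaves}, Birkh\"auser, 2003.

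\bibitem[Te1]{Te1} B. Teissier, \emph{Cycles \'evanescents, sections planes et conditions de Whitney}, Ast\'erisque 7--8 (1973).

\bibitem[Te2]{Te2} B. Teissier, \emph{Vari\'et\'es polaires I. Invariants polaires des singularit\'es d'hypersurfaces}, Invent. Math. 40 (1977).

\bibitem[Ve]{Ve} J.-L. Verdier, \emph{Sp\'ecialisation de faisceaux et monodromie mod\'er\'ee}, Ast\'erisque 101--102 (1983).

\end{thebibliography}

\end{document}
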